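\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{On the persistence of stripes at positive temperature\\ in the dipolar Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

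\begin{document}
\maketitle

\begin{abstract}
We consider the two-dimensional Ising model in which a nearest-neighbor ferromagnetic coupling $J$ competes with the dipolar repulsion $|x-y|^{-3}$. For every large $J$ outside a discrete set, we prove that stripe order persists at low temperature. If $h$ is the optimal width, there are exactly $4h$ extremal periodic Gibbs states, one for each position and orientation of the stripes. The result extends to the kernels $|x-y|^{-p}$ with $p>5/2$ in dimension two and $p>4$ in dimension three. In the dipolar case the interaction across a contour is not bounded by its length, so that the tail cannot be treated as a surface effect. We get around this by showing that a striped phase is neutral and feels the rest of the system only at second order.
\end{abstract}

\section{Introduction}

Stripe formation in thin magnetic films is commonly described by the formal Hamiltonian
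\begin{equation}\label{ham}
H(\sigma):=-J\sum_{\{x,y\}:\,|x-y|=1}\sigma_x\sigma_y+\sum_{\{x,y\}:\,x\ne y}\frac{\sigma_x\sigma_y}{|x-y|^p},\qquad \sigma\in\{\pm1\}^{\Z^d},
\end{equation}
where $d\ge2$, $J>0$ and $p>d$. The physical case is the dipolar one, $d=2$ and $p=3$. The functional of Goldman and Runa \cite{GR} is the continuous version of \eqref{ham}. For $h\in\N$, let $\G_h$ be the set of the $2dh$ striped configurations
\[
g_x=(-1)^{\lfloor (x_i-j)/h\rfloor},\qquad 1\le i\le d,\quad 0\le j<2h .
\]
A computation (see Lemma \ref{lem:stripes}) gives an increasing sequence $J_h$ such that $h$ is the unique optimal width for $J\in(J_{h-1},J_h)$. Its limit $J_c:=\frac12\sum_{z\ne0}|z_1||z|^{-p}$ is infinite when $p\le d+1$. Simulations of the dipolar model show a striped phase at low temperature \cite{MWRD,DMW}. The rigorous work on these stripes has concerned ground states.

Our main result establishes the striped phase and identifies all the periodic Gibbs states.

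\begin{theorem}\label{thm:main}
Let $d=2$ and $p>5/2$, or $d=3$ and $p>4$. There is $h_0$ such that for every $h\ge h_0$ and every $J\in(J_{h-1},J_h)$, there are $\beta_0,c>0$ for which the following holds at every inverse temperature $\beta\ge\beta_0$.
\begin{itemize}
\item[i)] For $g\in\G_h$, the Gibbs measures in $[-N,N]^d$ with boundary condition $g$ converge to an extremal Gibbs state $\mu^g$. It is invariant under the periods of $g$, and for all $x,y\in\Z^d$,
\[
\mu^g(\sigma_x\ne g_x)\le e^{-c\beta},\qquad |\Cov_{\mu^g}(\sigma_x,\sigma_y)|\le e^{-c\beta}(1+|x-y|)^{-p}.
\]
\item[ii)] Every periodic Gibbs state is, in a unique way, a convex combination of the $2dh$ states $\mu^g$.
\end{itemize}
\end{theorem}

For the dipolar model, both translation and rotation symmetry are thus broken at low temperature, for every large $J$ outside the sequence $(J_h)$. With periodic boundary conditions we obtain long-range stripe order.

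\begin{corollary}\label{cor:torus}
In the setting of Theorem \ref{thm:main}, the Gibbs measures on $(\Z/L\Z)^d$ converge as $L\to\infty$ to $\mu:=\frac1{2dh}\sum_g\mu^g$. If $\mathrm{tri}$ denotes the $2$-periodic function equal to $1-2|t|$ on $[-1,1]$, then
\[
\sup_{x\in\Z^d}\Big|\mu(\sigma_0\sigma_x)-\frac1d\sum_{i=1}^d\mathrm{tri}(x_i/h)\Big|\le4e^{-c\beta}.
\]
\end{corollary}

Theorem \ref{thm:main} follows from two statements. Call $x$ a \emph{defect} of $\sigma$ if $\sigma$ agrees with no element of $\G_h$ on $x+[-2h,2h]^d$, and let $D(\sigma)$ be the set of defects. If $\sigma$ differs from $g\in\G_h$ at finitely many sites, we call it a \emph{finite perturbation} of $g$ and write $H(\sigma|g)$ for the difference of their energies. The first statement is the zero-temperature input (see Section \ref{sec:rigidity}).

\begin{theorem}\label{thm:peierls}
Let $d\in\{2,3\}$ and $p>2d-2$. There is $h_0$ such that for $h\ge h_0$ and $J\in(J_{h-1},J_h)$, there is $c_P>0$ with
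\begin{equation}\label{peierls}
H(\sigma|g)\ge c_P\,\#D(\sigma)\qquad\text{for every $g\in\G_h$ and every finite perturbation $\sigma$ of $g$.}
\end{equation}
\end{theorem}

The second statement is the core of the paper. It concerns a general pair interaction $\sum_{\{x,y\}}V(x-y)\sigma_x\sigma_y$, with no sign or smallness condition.

\begin{theorem}\label{thm:general}
Let $d\ge2$ and $h\ge1$. Let $V:\Z^d\to\R$, with $V(0)=0$, be invariant under permutations and reflections of the coordinates and satisfy
\begin{equation}\label{hypV}
\sum_z|z|^{1/2}|V(z)|<\infty,\qquad \sum_z|z|\,|\nabla V(z)|<\infty .
\end{equation}
If \eqref{peierls} holds, then so do the conclusions of Theorem \ref{thm:main}, with $(1+|\cdot|)^{-p}$ replaced by a summable function. If $|V(z)|\le C|z|^{-p}$ for some $p>d$, no replacement is needed.
\end{theorem}

The interaction in \eqref{ham} satisfies \eqref{hypV} exactly when $p>d+1/2$.

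\medskip
We next describe the obstruction and the proofs. For short-range interactions, one passes from the Peierls condition \eqref{peierls} to positive temperature by Pirogov--Sinai theory \cite{PS,Zah}, which Park \cite{Park} extended to $p>3d+1$. The theory rests on the fact that the inside and the outside of a contour interact through a surface term. This requires $\sum|z||V(z)|<\infty$, that is $p>d+1$. The restriction is not a technical one: Biskup, Chayes and Kivelson \cite{BCK} proved that an arbitrarily weak repulsive tail with $d<p\le d+1$ destroys ferromagnetic order at all temperatures. The contour arguments of \cite{ABEH} reach every $p>d$, but they use a ferromagnetic tail and erase contours by flipping spins. Here the tail is repulsive, and no flip turns horizontal stripes into vertical ones.

The spins outside a region $\Lambda$ create inside it a field $b$ of size $\dist(\cdot,\Lambda^c)^{d-p}$. In the dipolar model and for a square of side $\ell$, the norm $\|b\|_1$ can be of order $\ell\log\ell$, which eventually exceeds the energy of any contour of length $O(\ell)$. However, $\|b\|_2^2$ and $\|\nabla b\|_1$ are of order $\ell$. We show that the free energy of a striped phase is sensitive only to these two quantities. The reason is that stripes are invariant under a spin flip followed by a shift by half a period, so that their thermal excitations are neutral on average. We make this quantitative in Lemma \ref{lem:swap}, by exchanging excitations between two independent copies of the system. This combines the ideas of disagreement percolation \cite{BM} and of two-replica random-cluster representations \cite{ES,CMR}. The outcome is Proposition \ref{prop:surface}: for any region and any exterior configuration, the free energy is a bulk term plus a surface error. An induction on the size of the contours, in the spirit of \cite{Zah}, then closes the argument. No cluster expansion is used.

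The proof of Theorem \ref{thm:peierls} starts from the splitting into one-dimensional terms and an angle term in \cite[Lemma 3.2]{GR}, and refines the one-dimensional estimate \cite[Lemma 3.4]{GR}. We apply them only to a part of the kernel. That part is built from the comparison kernels with which Reggiani \cite{Reg} proved the optimality of lamellae for the continuous Yukawa energy. Reggiani's comparison is sharp at the optimal \emph{real} width. What has to be added is the passage to the lattice and a localization which detects the optimal \emph{integer} width. The classification of defects into corners, holes and stripes of the wrong width is that of Giuliani and Seiringer \cite{GS}.

\medskip
Some cases remain outside our results. We do not treat the values $J=J_h$, where two widths compete, nor small $h$, nor the exponents $d<p\le d+1/2$. Our $\beta_0$ is not uniform in $h$. For $d=3$ and $7/2<p\le4$ we only cover a part of each interval (see Remark \ref{rem:d3}).

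The ground states of \eqref{ham} were studied in \cite{GLL,GLS}, and for $p>2d$ a bound of the type \eqref{peierls} was proved in \cite{GS}. In the dipolar case, Fermi and Giuliani \cite{FG} showed that stripes are optimal among configurations with straight domain walls. Theorem \ref{thm:torus} below contains their Conjecture~1 for $J\neq J_h$. In the continuum, the analysis of \cite{GR} was followed by proofs of exact optimality in \cite{DR,Ker}, in \cite{DR2} for the Euclidean perimeter, and in \cite{Reg} for the Coulomb and Yukawa kernels. All these works are at zero temperature. A contour argument for another long-range model with competing interactions is given in \cite{EWZZ}.

\medskip
Section \ref{sec:not} fixes the notation. In Section \ref{sec:ham} we decompose the energy, and in Section \ref{sec:rigidity} we prove Theorem \ref{thm:peierls}. Sections \ref{sec:contours}--\ref{sec:gibbs} are independent of these two and prove Theorem \ref{thm:general}. They introduce the contours, show that all of them are stable, and classify the Gibbs states.

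\section{Notation}\label{sec:not}

We write $A\les B$ if $A\le CB$, and $A\sim B$ if $A\les B\les A$. In Sections \ref{sec:ham} and \ref{sec:rigidity} the constant depends only on $d$ and $p$. Afterwards it depends only on $d$, $V$, $h$ and $c_P$. The Euclidean norm is $|\cdot|$, but \emph{distances} are always measured with $|\cdot|_\infty$. We let $B(x,r)$ be the set of sites within distance $r$ of $x$, $B_N:=B(0,N)$ and $A^{+r}:=\bigcup_{x\in A}B(x,r)$. Sites or sets at distance at most one are \emph{adjacent}, and connectedness refers to this relation.

For a function $\varphi$ on $\Z^d$ we set $\partial_z\varphi:=\varphi(\cdot+z)-\varphi$, $\partial_i:=\partial_{e_i}$ and $\nabla:=(\partial_1,\dots,\partial_d)$. We denote by $\partial\Lambda$ the set of nearest-neighbor edges between $\Lambda$ and $\Lambda^c$. Following a lattice path from $0$ to $z$ gives
\begin{equation}\label{transl}
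\|\partial_z\varphi\|_1\le|z|_1\|\nabla\varphi\|_1,\qquad \#\{x\in\Lambda: x-z\notin\Lambda\}\le|z|_1\,\#\partial\Lambda .
\end{equation}
The notation $\Lambda\uparrow\Z^d$ means that $\Lambda$ eventually contains every finite set.

\subsection{Gibbs states}
Let $V$ be even and summable with $V(0)=0$, and write $V\varphi:=V*\varphi$. If $\sigma$ and $\sigma+\xi$ differ at finitely many sites, then
\begin{equation}\label{relH}
H(\sigma+\xi|\sigma)=\la V\sigma,\xi\ra+\tfrac12\la V\xi,\xi\ra .
\end{equation}
The Gibbs measure in a finite set $\Lambda$ with boundary condition $\sigma$ gives to each configuration $\sigma'$ equal to $\sigma$ outside $\Lambda$ a probability proportional to $e^{-\beta H(\sigma'|\sigma)}$. A \emph{Gibbs state} is a probability measure which has these conditional distributions. It is \emph{periodic} if it is invariant under a subgroup of $\Z^d$ of finite index. Limits of finite-volume Gibbs measures, with fixed or periodic boundary conditions, are Gibbs states (see \cite[Ch.~6]{FV}).

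\section{The Hamiltonian and preliminary results}\label{sec:ham}

In this section and the next one, $d\in\{2,3\}$, $p>d$ and $K(z):=|z|^{-p}$ for $z\ne0$. For a configuration $\sigma$ on the torus $(\Z/L\Z)^d$, let $N_z:=\#\{x:\sigma_x\ne\sigma_{x+z}\}$. Up to a constant, the energy is
\[
H_L(\sigma):=2J\sum_{i=1}^dN_{e_i}-\sum_{z\ne0}K(z)N_z .
\]
A \emph{corner} is the center of a plaquette $\{x,x+e_i,x+e_j,x+e_i+e_j\}$, $i<j$, with $\partial_i\partial_j\sigma(x)\ne0$. Let $N_c$ be the number of corners. In a box without corners, $\sigma$ is a sum of functions of one coordinate. Since it takes only two values, it depends there on a single coordinate.

\begin{lemma}\label{lem:split}
Let $I_z:=\sum_iN_{z_ie_i}-N_z$. Then $0\le I_z\le2|z|^2N_c$ and $\sum_{|z|^2=2}I_z\ge N_c$.
\end{lemma}
\begin{proof}
As in \cite[Lemma 3.2]{GR},
\[
N_y+N_{y'}-N_{y+y'}=2\,\#\{x:\sigma_x\ne\sigma_{x+y}\ne\sigma_{x+y+y'}\}.
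\]
At every such $x$ we have $|\partial_y\partial_{y'}\sigma|\ge2$. Taking $y=z_ie_i$ and $y'=\sum_{j>i}z_je_j$ and summing over $i$, we get
\[
0\le I_z\le\sum_{i<j}|z_i||z_j|\,\|\partial_i\partial_j\sigma\|_1\le2|z|^2N_c .
\]
Next, $I_{e_i+e_j}+I_{e_i-e_j}$ is the sum over the $ij$-plaquettes of the number of sides minus the number of diagonals which join opposite spins. This difference is $1$ or $4$ at a corner and $0$ otherwise.
\end{proof}

Let $u$ be the function on $(\R/L\Z)^d$ equal to $\sigma_x$ on the unit cube centered at $x$. For an even $\varphi\in L^1(\R^d)$, define $\widetilde\varphi(z):=\int\varphi(z+y)\prod_i(1-|y_i|)_+\,dy$. Then
\begin{equation}\label{cont}
-\sum_z\widetilde\varphi(z)N_z=\frac12\la u,\varphi*u\ra-\frac{L^d}2\int_{\R^d}\varphi .
\end{equation}
Let $Y_\kappa>0$ be the fundamental solution of $\kappa^2-\Delta$ in $\R^d$. We now find a superposition of these kernels which cannot be distinguished from $K$ on one-dimensional configurations.

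\begin{lemma}\label{lem:kernel}
There is a positive measure $d\rho=\varrho(\kappa)d\kappa$ on $(0,\infty)$, with $\varrho\sim\kappa^{p-d+1}$ on $(0,1)$ and $\varrho$ bounded and exponentially decaying, such that $Y:=\int Y_\kappa\,d\rho\in L^1(\R^d)$ satisfies
\begin{gather}
\sum_{z_1=n}\widetilde Y(z)=\sum_{z_1=n}K(z)\quad\text{for }n\ne0,\label{rows}\\
\widetilde Y(z)\le K(z)+C|z|^{-p-2}\quad\text{for }z\ne0.\label{upperY}
\end{gather}
\end{lemma}
\begin{proof}
By scaling, $|x|^{-p}=c_0\int_0^\infty Y_\kappa(x)\kappa^{p-d+1}d\kappa$ for some $c_0>0$. For $n\ne0$, Poisson summation gives $\sum_{z_1=n}Y_\kappa(z)=\sum_{j\in\Z^{d-1}}e^{-\kappa_j|n|}/(2\kappa_j)$, where $\kappa_j^2:=\kappa^2+4\pi^2|j|^2$. Changing variables in each term,
\begin{equation}\label{rowK}
\sum_{z_1=n}K(z)=\int S(\kappa)\frac{e^{-\kappa|n|}}{2\kappa}\,d\rho,\qquad
\varrho(\kappa):=\frac{c_0\,\kappa}{S(\kappa)}\sum_j(\kappa^2-4\pi^2|j|^2)_+^{(p-d)/2},
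\end{equation}
where we choose $S(\kappa):=\int e^{\kappa t}(1-|t|)_+dt=4\kappa^{-2}\sinh^2(\kappa/2)\ge1$. The stated bounds on $\varrho$ follow, and $\int Y=\int\kappa^{-2}d\rho<\infty$. The integral of $Y_\kappa$ over $\{x_1=t\}$ is $e^{-\kappa|t|}/(2\kappa)$, which gives \eqref{rows}. Finally, $\varrho\le c_0\kappa^{p-d+1}+C\kappa^{p-d+3}$, so that $Y(x)\le|x|^{-p}+C|x|^{-p-2}$. For large $z$, \eqref{upperY} follows by a Taylor expansion, whose linear term averages to zero. The remaining $z$ are finitely many.
\end{proof}

For real $w>0$, define
\[
\Theta(w):=\int\frac{\tanh(\kappa w/2)}{\kappa^3}\,d\rho,\qquad \Phi(w):=\Theta(w)-w\Theta'(w),\qquad e(w):=\frac{2J-\Theta(w)}{w}.
\]

\begin{lemma}\label{lem:stripes}
For $w\in\N$, the energy per site of the stripes of width $w$ is $e(w)$. The numbers $J_h:=\frac12\big((h+1)\Theta(h)-h\Theta(h+1)\big)$ increase strictly to $J_c$. If $h\ge2$ and $J\in(J_{h-1},J_h)$, then $h$ is the unique minimizer of $e$ in $\N$. The minimizer $a$ of $e$ in $(0,\infty)$ then satisfies
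\begin{equation}\label{propa}
|a-h|<1,\qquad \Phi(a)=2J,\qquad e(a)=-\Theta'(a),\qquad 0\le e(h)-e(a)\les a^{d-p-2}.
\end{equation}
\end{lemma}
\begin{proof}
For stripes orthogonal to $e_1$, $N_z$ depends only on $z_1$, so that by \eqref{rows} we may replace $K$ by $\widetilde Y$. On a stripe $\{|t|<w/2\}$ we have $u\,(Y_\kappa*u)=\kappa^{-2}\big(1-\cosh(\kappa t)/\cosh(\kappa w/2)\big)$. Together with \eqref{cont}, this proves the first claim.

We have
\[
0<-\Theta''(w)\les\int_0^\infty e^{-\kappa w}\kappa^{p-d}d\kappa\les w^{d-p-1}.
\]
Hence $\Phi$ is strictly increasing, and $w^2e'(w)=\Phi(w)-2J$ changes sign at most once. The difference $e(h+1)-e(h)$ has the sign of $J_h-J$. Rolle's theorem for $J=J_h$ gives $\Phi(h)<2J_h<\Phi(h+1)$. Thus $2J_h$ increases strictly to $\Phi(\infty)=\int\kappa^{-3}d\rho$. This equals $2J_c$, by \eqref{rowK} and $\sum_{n\ge1}ne^{-\kappa n}=1/(\kappa^2S(\kappa))$.

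If $J\in(J_{h-1},J_h)$, then $e(h)<e(h\pm1)$. Therefore $e$ decreases up to some $a\in(h-1,h+1)$ and increases afterwards. The two identities in \eqref{propa} express $e'(a)=0$. The last estimate follows from $h(e(h)-e(a))=\Theta(a)+(h-a)\Theta'(a)-\Theta(h)$ and the bound on $\Theta''$.
\end{proof}

From now on $h$, $J$ and $a$ are as in this lemma. Following \cite{Reg}, we set
\[
\omega_\kappa:=\cosh^{-2}(\kappa a/2),\qquad f_\kappa(t):=\frac{\omega_\kappa}{4\kappa}\sinh\big(\kappa(a-|t|)_+\big),
\]
and we let $f:=\int f_\kappa\,d\rho$. For a lattice line $\ell$ parallel to a coordinate axis, let $u_\ell$ be the restriction of $u$ to $\ell$, let $n_\ell$ be its number of jumps, and let $N_\ell(t):=|\{s\in\R/L\Z:u_\ell(s)\ne u_\ell(s+t)\}|$. Finally, let
\[
q:=\cos\big(\tfrac a2\sqrt{-\Delta}\big)u .
\]
This is the solution at time $a/2$ of the wave equation with data $(u,0)$. In particular, it depends locally only on the values of $u$ within distance $a/2$.

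\begin{lemma}\label{lem:identity}
There is an even $Q\in L^1(\R^d)$, with $Q\le Y$ and $\widetilde Q\le2\Theta'(a)$, such that
\begin{equation}\label{identity}
H_L(\sigma)-e(a)L^d=\mathcal C+\mathcal L+\mathcal W
\end{equation}
for every $\sigma$, where
\[
\mathcal C:=\sum_{z\ne0}(K-\widetilde Q)(z)I_z,\quad
\mathcal L:=\sum_\ell\int_\R f(t)\big(n_\ell|t|-N_\ell(t)\big)dt,\quad
\mathcal W:=\frac12\int\omega_\kappa\la q,Y_\kappa*q\ra\,d\rho .
\]
\end{lemma}
\begin{proof}
Since $\kappa^2f_\kappa-f_\kappa''=\delta_0-\frac{\omega_\kappa}4(\delta_{-a}+2\delta_0+\delta_a)$, we have
\[
\widehat f_\kappa(k)=\frac{1-\omega_\kappa\cos^2(ak/2)}{\kappa^2+k^2}.
\]
For $d=3$ let $F_\kappa(x):=-f_\kappa'(|x|)/(2\pi|x|)$. For $d=2$ let $F_\kappa$ be the integral of this function in $x_3$. In both cases $F_\kappa$ is radial and non-negative, and its integral over $\{x_1=t\}$ is $f_\kappa(t)$. Hence $\widehat F_\kappa(k)=\widehat f_\kappa(|k|)$. The function $Q:=Y-\int F_\kappa\,d\rho\le Y$ thus has Fourier transform
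\[
\widehat Q(k)=\cos^2(a|k|/2)\int\frac{\omega_\kappa}{\kappa^2+|k|^2}\,d\rho .
\]
By Plancherel, $\widetilde Q\le\sup\widehat Q=\widehat Q(0)=2\Theta'(a)$. By \eqref{cont} and \eqref{propa},
\[
-\sum_z\widetilde Q(z)N_z=\mathcal W+e(a)L^d .
\]
By \eqref{rows}, the sum of $K-\widetilde Q$ over $\{z_i=n\}$ is $\int f(t)(1-|t-n|)_+dt$ for $n\ne0$. The function $N_\ell$ vanishes at $0$ and is affine between integers. Therefore
\[
-\sum_{z\ne0}(K-\widetilde Q)(z)N_z=\mathcal C-\sum_\ell\int f(t)N_\ell(t)\,dt .
\]
Finally, $\int f_\kappa|t|\,dt=\kappa^{-3}\big(\tanh(\kappa a/2)-\kappa a\omega_\kappa/2\big)$, so that $\int f|t|\,dt=\Phi(a)=2J$. Since $\sum_iN_{e_i}=\sum_\ell n_\ell$, we obtain \eqref{identity}.
\end{proof}

\section{A rigidity estimate}\label{sec:rigidity}

We bound from below the three terms of \eqref{identity}. Replacing $L$ by a multiple, we may assume that $L>100a$.

\begin{lemma}\label{lem:corners}
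If $h$ is large enough, then $\mathcal C\ges N_c$.
\end{lemma}
\begin{proof}
By \eqref{upperY} and Lemma \ref{lem:identity}, $(K-\widetilde Q)(z)\ge\max\big(-C|z|^{-p-2},K(z)-2\Theta'(a)\big)$. As $a\to\infty$ we have $\Theta'(a)\to0$. Hence $\sum_z|z|^2(K-\widetilde Q)_-\to0$ by dominated convergence, while $K-\widetilde Q\ges1$ for $|z|^2=2$. We conclude by Lemma \ref{lem:split}.
\end{proof}

A \emph{run} is the part of a lattice line between two consecutive jumps of $u$. We denote its length by $w$. It is \emph{narrow} if $w<3a/4$. It is \emph{regular} if neither it nor any of its two neighbors on the line is narrow. Let
\[
\delta_1(w):=2\int f(t)(|t|-w)_+dt .
\]

\begin{lemma}\label{lem:lines}
There is $c>0$, depending only on $d$ and $p$, such that
\[
\mathcal L\ge\sum_{\text{regular runs}}\delta_1(w)+c\,a^{d+1-p}\,\#\{\text{narrow runs}\},
\]
with equality if there are no narrow runs.
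\end{lemma}
\begin{proof}
Fix $\ell$ and $0<t\le a$, and let $n(s)$ be the number of jumps in the window $(s,s+t)$. Then $n_\ell t=\int n(s)ds$, and $N_\ell(t)$ is the measure of the set where $n$ is odd. Hence
\[
n_\ell t-N_\ell(t)=\int2\lfloor n(s)/2\rfloor\,ds .
\]
A window which contains a regular run contains no other run, and then the integrand equals $2$. For any other window, the integrand is at least $(n-1)_+$, the number of runs contained in it. A given run is contained in the window for a set of $s$ of measure $(t-w)_+$. Thus a regular run contributes $\delta_1(w)$, and a narrow one at least $\frac12\delta_1(3a/4)$. Since $f_\kappa(t)\ges(a-|t|)_+$ for $\kappa\le1/a$, we have $\delta_1(3a/4)\ges a^3\rho((0,1/a))\ges a^{d+1-p}$.
\end{proof}

We turn to $\mathcal W$. Let $u_w$ be the square wave of width $w$ which equals $1$ on $(-w/2,w/2)$, and let $q_w:=\frac12(u_w(\cdot+a/2)+u_w(\cdot-a/2))$. Let $\varphi_{\kappa,w}$ be the periodic solution of $\kappa^2\varphi-\varphi''=q_w$. It is even and changes sign under a shift by $w$, so it vanishes at $\pm w/2$. Set
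\[
E_\kappa(w):=\int_{-w/2}^{w/2}q_w\varphi_{\kappa,w}=\int_{-w/2}^{w/2}(\varphi_{\kappa,w}')^2+\kappa^2\varphi_{\kappa,w}^2,\qquad
\delta_2(w):=\frac12\int\omega_\kappa E_\kappa(w)\,d\rho .
\]
Applying \eqref{identity} to the stripes of integer width $w\ge3a/4$, for which $\mathcal C=0$, we find
\begin{equation}\label{deltas}
\delta_1(w)+\delta_2(w)=w\,(e(w)-e(a)).
\end{equation}

A \emph{hole} is an open cube of side $2a$ on which $u$ is constant. We introduce three finite sets:
\begin{itemize}
\item $\Sigma_1$ is the set of corners;
\item $\Sigma_2$ is a maximal $4a$-separated set of centers of narrow runs at distance more than $2a$ from $\Sigma_1$;
\item $\Sigma_3$ is a maximal $4a$-separated set of centers of holes.
\end{itemize}
Let $\Sigma$ be their union and $R:=\dist(\cdot,\Sigma)\in[0,\infty]$. Then $R\le4a$ at the center of every narrow run and of every hole.

Suppose that $R(y)>12a$. Within distance $11a$ of $y$, the function $u$ depends on a single coordinate $x_i$, and it is not constant. We call \emph{fiber} of $y$ the maximal segment through $y$ in direction $e_i$ on which $u$ is constant. Its length $w$ is less than $2a$, since otherwise a hole would be centered within distance $a$ of $y$. The fiber and its two neighbors have length at least $3a/4$, since otherwise a narrow run would be centered within distance $3a$ of $y$.

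Call a run \emph{good} if $w<2a$ and $R>17a$ at its center. By the above, good runs are fibers, they are regular and pairwise disjoint, and they cover all the sites where $R>18a$.

\begin{lemma}\label{lem:wave}
There is $c>0$, depending only on $d$ and $p$, such that
\[
\mathcal W\ge\sum_{\text{good runs}}\delta_2(w)+c\,a^{2d-p}\,\#\Sigma_3 .
\]
\end{lemma}
\begin{proof}
For every $\psi\in H^1((\R/L\Z)^d)$,
\begin{equation}\label{dual}
\la q,Y_\kappa*q\ra\ge\int2q\psi-|\nabla\psi|^2-\kappa^2\psi^2 .
\end{equation}
Let $\chi:=\min\big(1,(R-14a)_+/(2a)\big)^2$, so that $a^2|\nabla\chi|^2\le\chi$. If $R(y)>12a$ and the fiber of $y$ has direction $e_i$, length $w$ and center $y^*$, we set
\[
\psi(y):=u(y)\,\chi(y^*)\,\varphi_{\kappa,w}(y_i-y_i^*).
\]
Elsewhere we set $\psi:=0$. This function vanishes at the ends of the fibers and on $\{R\le13a\}$, so it is Lipschitz.

By finite speed of propagation and d'Alembert's formula, $q(y)=u(y)q_w(y_i-y^*_i)$ on a fiber, because the neighboring segments are longer than $a/2$. By Poincar\'e's inequality, $\int_{-w/2}^{w/2}\varphi_{\kappa,w}^2\le a^2E_\kappa(w)$. Let $\nabla'$ denote the gradient in the directions orthogonal to the fiber. The integral along the fiber of the integrand in \eqref{dual} is then at least
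\[
E_\kappa(w)\big(2\chi-\chi^2-a^2|\nabla'\chi|^2\big)(y^*).
\]
This is always non-negative, and it equals $E_\kappa(w)$ if $R(y^*)>16a$. The unit cubes of a good run are filled by such fibers and have cross-section one. Each good run therefore contributes $E_\kappa(w)$.

For $\kappa\le1/a$ we add to $\psi$, for each $y\in\Sigma_3$, the function $u(y)a^2\zeta((\cdot-y)/a)$. Here $\zeta\in C_c^\infty((-\frac12,\frac12)^d)$ is fixed and satisfies $\int2\zeta-|\nabla\zeta|^2-\zeta^2>0$. The supports of these functions are disjoint from each other and from that of $\psi$, and $q=u(y)$ on them. Each one thus adds an amount $\ges a^{d+2}$ to the right-hand side of \eqref{dual}. We integrate in $\kappa$ and use $\int_0^{1/a}\omega_\kappa\,d\rho\ges a^{d-p-2}$.
\end{proof}

\begin{theorem}\label{thm:torus}
Under the assumptions of Theorem \ref{thm:peierls}, every configuration on $(\Z/L\Z)^d$ satisfies
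\[
H_L(\sigma)\ge e(h)L^d+c_P\,\#D(\sigma),
\]
with $c_P>0$ independent of $L$.
\end{theorem}
\begin{proof}
Within distance $a$ of a point of $\Sigma_2$, the function $u$ depends on one coordinate, so that $\ges a^{d-1}$ narrow runs are centered there. The three lemmas above and \eqref{deltas} therefore give
\[
H_L(\sigma)-e(a)L^d\ge c\min(1,a^{2d-p})\,\#\Sigma+\sum_{\text{good runs}}w\,(e(w)-e(a)).
\]
At most $Ca^d\#\Sigma$ sites are not covered by good runs. Hence
\begin{equation}\label{final}
H_L(\sigma)-e(h)L^d\ge\Big[c\min(1,a^{2d-p})-Ca^d\big(e(h)-e(a)\big)\Big]\#\Sigma+\sum_{\text{good runs}}w\,(e(w)-e(h)).
\end{equation}
By \eqref{propa}, $a^d(e(h)-e(a))\les a^{2d-2-p}$. Since $p>2d-2$, the bracket is positive for $h$ large. By Lemma \ref{lem:stripes}, $e(w)-e(h)$ is bounded below by a positive constant for integers $w\ne h$.

If $R(x)>21a$, then $B(x,2h)$ is covered by parallel good runs. If all of them have length $h$, then $x$ is not a defect. Every defect thus lies within distance $21a$ of $\Sigma$ or of a good run of length $w\ne h$, and the claim follows from \eqref{final}.
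\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:peierls}]
For $L\in2h\N$ large, a finite perturbation $\sigma$ of $g$ defines a configuration on the torus with the same number of defects. Since $K$ is summable, $H_L(\sigma)-e(h)L^d=H_L(\sigma)-H_L(g)$ converges to $H(\sigma|g)$.
\end{proof}

\begin{remark}\label{rem:d3}
For any $p>d$ and $h$ large, the bracket in \eqref{final} is positive when $a$ is close to $h$, that is when $J$ is close to $\Phi(h)/2$. For $d=3$ and $7/2<p\le4$, Theorem \ref{thm:main} therefore holds on a non-empty open subinterval of $(J_{h-1},J_h)$.
\end{remark}

\section{Contours and droplets}\label{sec:contours}

From now on we work under the assumptions of Theorem \ref{thm:general} and write $\G:=\G_h$. We fix an integer $r>4h$, to be chosen in Lemma \ref{lem:r}.

If $x\notin D(\sigma)$, its \emph{label} is the unique $g\in\G$ which agrees with $\sigma$ on $B(x,2h)$. Adjacent sites which are not defects have the same label. The \emph{clusters} of $\sigma$ are the components of $D(\sigma)^{+r}$. We use the following topological fact \cite[Lemma 2]{Tim}: if $C$ is finite and connected and $U$ is a component of $C^c$, then the sites of $C$ adjacent to $U$ form a connected set.

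\begin{lemma}\label{lem:cut}
Let $C$ be a finite cluster of $\sigma$ and $U$ a component of $C^c$. The sites within distance $r$ of both $U$ and $U^c$ are not defects and have a common label $g_U$. Replacing $\sigma$ by $g_U$ on one of the sets $U$, $U^c$ erases the defects in that set, and changes neither the defects nor the labels in the other.
\end{lemma}
\begin{proof}
If $x$ is a defect, then $B(x,r)$ lies in one cluster, hence in $U$ or in $U^c$. The sites in question are therefore not defects. Each of them is joined, by a path of such sites, to a site of $C$ adjacent to $U$. They thus form a connected set and have a common label. Since $r>4h$, this set contains every cube $B(x,2h)$ which meets both $U$ and $U^c$. The last claim follows.
\end{proof}

\begin{definition}
A \emph{contour} is a configuration $\gamma$ with exactly one cluster $\bar\gamma$, which is finite. We set $|\gamma|:=\#D(\gamma)$. The \emph{hull} $[\gamma]$ is the complement of the infinite component of $\bar\gamma^c$, and the \emph{type} of $\gamma$ is its label on that component.

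If $\gamma$ has type $g$, a \emph{$g$-droplet with contour $\gamma$} is a function $\xi$, vanishing outside $[\gamma]$, such that $g+\xi$ is a configuration which has $\bar\gamma$ as a cluster, equals $\gamma$ on $\bar\gamma$, and has all its defects in $[\gamma]$. Its hull is $[\gamma]$. A \emph{$g$-family in $\Lambda$} is a set of $g$-droplets whose hulls are contained in $\Lambda$ and pairwise non-adjacent. We identify a family with the sum of its droplets.
\end{definition}

If $C$ is a finite cluster of $\sigma$, replacing $\sigma$ by $g_U$ on every component $U$ of $C^c$ gives a contour $\gamma$ with $\bar\gamma=C$. We call it a \emph{contour of $\sigma$}. The hulls of two contours of $\sigma$ are nested or non-adjacent. Cutting with Lemma \ref{lem:cut}, and gluing back, gives the usual correspondences (compare \cite[Ch.~7]{FV}).
\begin{itemize}
\item[(C1)] A droplet vanishes within distance $r$ of the complement of its hull. The map $\xi\mapsto g+\xi$ is a bijection from the finite $g$-families to the finite perturbations of $g$. The set $D(g+\xi)$ is the disjoint union of the defect sets of the droplets.
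\item[(C2)] Let $\gamma$ have type $g$. Let $U_1,\dots,U_k$ be the finite components of $\bar\gamma^c$, with labels $g_1,\dots,g_k$, and let $\Lambda_j:=U_j\setminus\bar\gamma^{+1}$. The droplets with contour $\gamma$ are exactly the functions $\gamma-g+\sum_j\xi_j$, where $\xi_j$ is a $g_j$-family in $\Lambda_j$. Their number of defects is $|\gamma|+\sum_j\#D(g_j+\xi_j)$.
\item[(C3)] If $\gamma$ is a contour of $\sigma$ of type $g$, then $(\sigma-g)\one_{[\gamma]}$ is a droplet with contour $\gamma$. If this droplet is replaced by any $g$-family in $[\gamma]$, every contour $\gamma'$ of $\sigma$ with $\bar\gamma'\not\subset[\gamma]$ remains a contour.
\end{itemize}
The set $D(\gamma)$ is connected by steps of length at most $2r+1$, and $\gamma$ is determined by $D(\gamma)$ and its values on $\bar\gamma$. Hence
\begin{equation}\label{count}
\diam[\gamma]+\#\partial[\gamma]+\sum_j\#\partial\Lambda_j\les|\gamma|,\qquad \#\{\gamma:\ 0\in[\gamma],\ |\gamma|=k\}\le C^k .
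\end{equation}

We now introduce the symmetry on which the proof rests. Let $\hh:=(h,\dots,h)$ and
\[
(\theta\zeta)_x:=-\zeta_{x-\hh}.
\]
The map $\theta$ preserves the energy and fixes every $g\in\G$. If $\zeta$ has finite support, then $\la\varphi,\zeta-\theta\zeta\ra=2\la\varphi,\zeta\ra+\la\partial_\hh\varphi,\zeta\ra$ for every $\varphi$. Therefore
\begin{equation}\label{neutral}
2|\la\varphi,\zeta\ra|\le\la|\varphi|,|\zeta-\theta\zeta|\ra+\la|\partial_\hh\varphi|,|\zeta|\ra .
\end{equation}
A first consequence is that a bare contour interacts weakly with its exterior.

\begin{lemma}\label{lem:r}
If $r$ is large enough, then for every contour $\gamma$ of type $g$ and every $\eta:\Z^d\to[-2,2]$ vanishing on $[\gamma]$,
\[
H(\gamma|g)+\la V\eta,\gamma-g\ra\ge\tfrac12c_P|\gamma| .
\]
\end{lemma}
\begin{proof}
Let $A$ be the set of sites which are defects of $\gamma$ or have a label other than $g$. By Lemma \ref{lem:cut}, $\dist(A,[\gamma]^c)>r$. Every edge of $\partial A$ contains a defect, so that $\#\partial A\le2d|\gamma|$. The function $\zeta:=\gamma-g$ is supported in $A$, and $\zeta-\theta\zeta=\gamma-\theta\gamma$ is supported in $D(\gamma)$. Both are bounded by $2$. By \eqref{neutral} and \eqref{transl},
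\[
|\la V\eta,\zeta\ra|\le2|\gamma|\sum_{|z|_\infty>r}|V(z)|+4d|\gamma|\sum_{|z|_\infty>r}|z|_1|\partial_\hh V(z)| .
\]
By \eqref{hypV}, this is at most $\frac12c_P|\gamma|$ for $r$ large. We conclude with \eqref{peierls}.
\end{proof}

\section{The stability result}\label{sec:stab}

Let $\Lambda$ be finite and $g\in\G$. We say that $\eta:\Z^d\to\R$ is \emph{admissible} for $(g,\Lambda)$ if $\eta=0$ on $\Lambda$ and $|g+\eta|\le1$. It describes an arbitrary exterior configuration. For an auxiliary parameter $s\ge0$, we give to a $g$-family $\xi$ the weight
\begin{equation}\label{weight}
\exp\big(-\beta H(g+\xi|g)-\beta\la V\eta,\xi\ra-s\,\#D(g+\xi)\big).
\end{equation}
For $0\le n\le\infty$, let $Z^g_{n,s}(\Lambda,\eta)$ be the total weight of the $g$-families in $\Lambda$ whose hulls have at most $n$ sites each. Let $\mu_{\Lambda,\eta}$ be the corresponding probability measure, in which we omit $g$, $n$ and $s$. By \eqref{relH}, these measures have the following \emph{consistency} property. Let $\Lambda_0\subset\Lambda$, and condition on the droplets whose hull is not contained in $\Lambda_0$, with sum $\xi'$. Then the other droplets have law $\mu_{\Lambda_1,\eta+\xi'}$, where $\Lambda_1$ is the set of sites of $\Lambda_0$ which are not adjacent to the hulls of $\xi'$.

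Let $W_s(\gamma,\eta)$ be the total weight of the droplets with contour $\gamma$, and let $\tau:=c_P\beta/4$. A contour $\gamma$ of type $g$ is \emph{stable} if
\begin{equation}\label{stable}
W_s(\gamma,\eta)\le e^{-(\tau+s)|\gamma|}Z^g_{\infty,s}([\gamma],\eta)\qquad\text{for all $s\ge0$ and all $\eta$ admissible for $(g,[\gamma])$.}
\end{equation}

\begin{theorem}\label{thm:stable}
If $\beta$ is large enough, every contour is stable.
\end{theorem}

We argue by induction, with the hypothesis
\[
(S_n):\qquad\text{every contour with $\#[\gamma]\le n$ is stable.}
\]
In what follows, the condition that $\beta$ is large never depends on $n$, $s$, $\Lambda$ or $\eta$. Under $(S_n)$, for distinct contours $\gamma_1,\dots,\gamma_k$,
\begin{equation}\label{product}
\mu_{\Lambda,\eta}\big(\text{$\xi$ has droplets with contours $\gamma_1,\dots,\gamma_k$}\big)\le\prod_je^{-(\tau+s)|\gamma_j|}.
\end{equation}
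Indeed, we may assume that the event is not empty. We use consistency with $\Lambda_0=[\gamma_1]$. The contour $\gamma_1$ can occur only if $\Lambda_1=[\gamma_1]$, and then its conditional probability is at most $e^{-(\tau+s)|\gamma_1|}$ by \eqref{stable}. We then iterate.

We first compare two such measures. Throughout this section,
\[
\eps:=e^{-s-\tau/3}.
\]

\begin{lemma}\label{lem:swap}
Let $\beta$ be large and assume $(S_n)$. There is an even function $\Gamma\ge0$, independent of $n$, with $\|\Gamma\|_1\le\eps$ and with the following properties. Let $\eta,\eta'$ be admissible for $(g,\Lambda)$, $(g,\Lambda')$, and let $b:=\one_\Lambda V\eta$, $b':=\one_{\Lambda'}V\eta'$. If $|O|\le2$ and $O$ depends only on the droplets whose hull meets a finite set $A$, then
\begin{equation}\label{compare}
|\mu_{\Lambda,\eta}(O)-\mu_{\Lambda',\eta'}(O)|\le\sum_{x\in A}\Gamma*\big(\one_{\Lambda\triangle\Lambda'}+|b-b'|\big)(x).
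\end{equation}
Moreover,
\begin{equation}\label{cov}
|\Cov_{\mu_{\Lambda,\eta}}(\xi_x,\xi_y)|\le\Gamma(x-y),\qquad \mu_{\Lambda,\eta}(x\text{ lies in a hull})\le\eps/2 .
\end{equation}
If $|V(z)|\le C|z|^{-p}$ with $p>d$, then $\Gamma(z)\le\eps(1+|z|)^{-p}$.
\end{lemma}
\begin{proof}
Set
\[
T(z):=2\sum_{\gamma:\ 0,z\in[\gamma]}e^{-(\tau+s)|\gamma|},\qquad M:=\one_{B_1}+4\beta|V|,\qquad \Gamma:=8\beta\sum_{k\ge0}(T*M)^{*k}*T,
\]
where the first sum runs over the contours of all types. By \eqref{count}, $T(z)\le e^{-s-\tau/2-|z|}$ for $\beta$ large. Since $\|M\|_1\les\beta$, we get $\|\Gamma\|_1\le\eps$. The pointwise bound on $\Gamma$ follows in the same way, because the norm $\sup_z(1+|z|)^p|\varphi(z)|$ is submultiplicative under convolution up to a constant. The second bound in \eqref{cov} follows from \eqref{product}.

Let $\xi$ and $\xi'$ be independent with laws $\mu_{\Lambda,\eta}$ and $\mu_{\Lambda',\eta'}$, and let $\zeta:=(\xi-\xi')/2$, so that $|\zeta|\le1$. Call \emph{blocks} the components of the union of all the hulls of $\xi$ and $\xi'$. If a block does not meet $\Lambda\triangle\Lambda'$, we may \emph{swap} it, that is exchange the droplets of $\xi$ and $\xi'$ inside it. This gives another allowed pair with the same blocks. It preserves $\xi+\xi'$ and the total number of defects, and it changes the sign of $\zeta$ on the block.

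By \eqref{relH}, the weight of $(\xi,\xi')$ is a factor invariant under swaps, multiplied by $\prod_le^{-E_l}$. Here the \emph{links} $l$ are the pairs of sites and the single sites, and
\[
E_{\{y,y'\}}:=2\beta V(y-y')\zeta_y\zeta_{y'},\qquad E_{\{y\}}:=\beta(b_y-b'_y)\zeta_y .
\]
Given $(\xi,\xi')$, declare each link open independently with probability $1-e^{E_l-|E_l|}\le2|E_l|$. In the joint law, a closed link carries the factor $e^{-|E_l|}$, which no swap changes. An open link carries the factor $e^{-E_l}-e^{-|E_l|}$.

Call \emph{islands} the maximal unions of blocks connected by open pairs. An island is \emph{pinned} if it meets $\Lambda\triangle\Lambda'$ or contains an open single site. Swapping all the blocks of an unpinned island, while keeping the links, does not change $E_l$ on any open link. It therefore preserves the joint weight and the islands. On the event that no pinned island meets $A$, swapping all the islands which meet $A$ is a measure-preserving involution which exchanges $O(\xi)$ and $O(\xi')$. Hence the left-hand side of \eqref{compare} is at most
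\[
4\sum_{x\in A}\mathbb P(x\text{ lies in a pinned island}).
\]

If $x$ lies in a pinned island, there is a chain of droplets, each taken from $\xi$ or from $\xi'$, with the following properties. The first hull contains $x$. Consecutive hulls are adjacent or joined by an open pair. The last hull contains a site of $\Lambda\triangle\Lambda'$ or an open single site. In a shortest chain the droplets are distinct, and so are the links, since a repetition would give a shortcut. We bound the probability of a given chain first over the links and then by \eqref{product}, applied to $\xi$ and to $\xi'$. Summing over the chains gives
\[
\mathbb P(x\text{ lies in a pinned island})\le\sum_{k\ge0}(T*M)^{*k}*T*\big(\one_{\Lambda\triangle\Lambda'}+2\beta|b-b'|\big)(x),
\]
where the factor $2$ in $T$ accounts for the choice between $\xi$ and $\xi'$. This proves \eqref{compare}.

Finally, if $(\Lambda',\eta')=(\Lambda,\eta)$, no island is pinned and $\Cov(\xi_x,\xi_y)=2\mathbb E(\zeta_x\zeta_y)$. Swapping the island of $x$ shows that only the event that $x$ and $y$ lie in the same island contributes. The same sum over chains gives the first bound in \eqref{cov}.
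\end{proof}

Applied directly, \eqref{compare} would produce an error proportional to $\|b\|_1$, which is too large when $p\le d+1$. The next proposition uses the symmetry $\theta$ to do better.

\begin{proposition}\label{prop:surface}
Let $\beta$ be large and assume $(S_n)$. There are numbers $P_{n,s}\ge0$ such that for every $g\in\G$, every finite $\Lambda$ and every admissible $\eta$,
\[
\big|\log Z^g_{n,s}(\Lambda,\eta)-P_{n,s}\,\#\Lambda\big|\le\#\partial\Lambda .
\]
\end{proposition}
\begin{proof}
\emph{Step 1: neutrality.} Let $m:=\mu_{\Lambda,\eta}(\xi)$ and $b:=\one_\Lambda V\eta$. The image of $\mu_{\Lambda,\eta}$ under $\theta$ is $\mu_{\Lambda+\hh,\theta\eta}$. Its mean is $\theta m$ and its field is $\theta b$. By Lemma \ref{lem:swap} with $O=\xi_x$,
\begin{equation}\label{mtheta}
\|m\|_\infty\le\eps,\qquad |m-\theta m|\le\Gamma*\big(\one_{\Lambda\triangle(\Lambda+\hh)}+|b|+|\theta b|\big).
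\end{equation}

\emph{Step 2: removing the exterior field.} We claim that
\begin{equation}\label{field}
\|b\|_2^2+\|\partial_\hh b\|_1\les\#\partial\Lambda .
\end{equation}
We have $|b|\le2\sum_z|V(z)|\one_{\Lambda\setminus(\Lambda+z)}$. By Minkowski's inequality and \eqref{transl},
\[
\|b\|_2\le2(\#\partial\Lambda)^{1/2}\sum_z|z|_1^{1/2}|V(z)| .
\]
Similarly, the sites $x$ with $x,x+\hh\in\Lambda$ contribute at most $2\,\#\partial\Lambda\sum_z|z|_1|\partial_\hh V(z)|$ to $\|\partial_\hh b\|_1$. There are $\les\#\partial\Lambda$ other sites where $\partial_\hh b\ne0$, and $|b|\le2\|V\|_1$. Thus \eqref{field} follows from \eqref{hypV}.

For $\lambda\in[0,1]$ the function $\lambda\eta$ is admissible. Let $m_\lambda$ be the corresponding mean, so that $\frac{d}{d\lambda}\log Z^g_{n,s}(\Lambda,\lambda\eta)=-\beta\la b,m_\lambda\ra$. By \eqref{neutral}, \eqref{mtheta} and Young's inequality,
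\[
2|\la b,m_\lambda\ra|\le\eps\|b\|_2\big(\|\one_{\Lambda\triangle(\Lambda+\hh)}\|_2+2\|b\|_2\big)+\eps\|\partial_\hh b\|_1\les\eps\,\#\partial\Lambda .
\]
Therefore
\begin{equation}\label{step2}
|\log Z^g_{n,s}(\Lambda,\eta)-\log Z^g_{n,s}(\Lambda,0)|\les\beta\eps\,\#\partial\Lambda .
\end{equation}

\emph{Step 3: the density of defects.} Let $\pi_\Lambda(x):=\mu_{\Lambda,0}(x\in D(g+\xi))\le\eps$. By \eqref{compare}, it has a limit $\pi(x)$ as $\Lambda\uparrow\Z^d$. The limit does not depend on the sequence, so that $\pi$ is $2h\Z^d$-periodic. We claim that
\begin{equation}\label{density}
\sum_{x\in\Lambda}|\pi_\Lambda(x)-\pi(x)|\les\eps\,\#\partial\Lambda .
\end{equation}
Let $X:=\Lambda^{+1}\setminus\Lambda$, so that $\#X\les\#\partial\Lambda$. For $N$ large, let $\Lambda':=B_N\setminus X$ and $\nu:=\mu_{\Lambda',0}$. By \eqref{compare},
\begin{equation}\label{d1}
\sum_x|\pi_{B_N}(x)-\pi_{\Lambda'}(x)|\le\eps\,\#X .
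\end{equation}
A hull contained in $\Lambda'$ lies either in $\Lambda$ or outside $\Lambda^{+1}$. Under $\nu$, given the droplets of the second kind, those of the first kind thus have law $\mu_{\Lambda,\xi\one_{\Lambda^c}}$. Let $\varphi_x:=V(x-\cdot)\one_{\Lambda^c}$. Using \eqref{compare} again,
\begin{equation}\label{d2}
\sum_{x\in\Lambda}|\pi_{\Lambda'}(x)-\pi_\Lambda(x)|\le\eps\sum_{x\in\Lambda}\nu\big(|\la\varphi_x,\xi\ra|\big).
\end{equation}
We estimate separately the fluctuation and the mean of $\la\varphi_x,\xi\ra$. By the product rule and \eqref{transl},
\begin{equation}\label{gradphi}
\sum_{x\in\Lambda}\|\nabla\varphi_x\|_1\les\Big(\|V\|_1+\sum_z|z||\nabla V(z)|\Big)\#\partial\Lambda\les\#\partial\Lambda .
\end{equation}
By \eqref{cov}, the standard deviation of $\la\varphi_x,\xi\ra$ is at most $\|\varphi_x\|_2$. Since $d\ge2$, the discrete Sobolev inequality gives
\[
\|\varphi_x\|_2\le\|\varphi_x\|_{d/(d-1)}\les\|\nabla\varphi_x\|_1 .
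\]
The standard deviations therefore add up to $\les\#\partial\Lambda$. For the mean $m:=\nu(\xi)$, \eqref{neutral} and \eqref{mtheta} with zero field give
\[
2\sum_{x\in\Lambda}|\la\varphi_x,m\ra|\le\big\la\one_\Lambda,|V|*\Gamma*\one_{\Lambda'\triangle(\Lambda'+\hh)}\big\ra+\eps\sum_{x\in\Lambda}\|\partial_\hh\varphi_x\|_1 .
\]
The last sum is $\les\#\partial\Lambda$ by \eqref{gradphi}. The set $\Lambda'\triangle(\Lambda'+\hh)$ is contained in the union of $X$, $X+\hh$ and $B_N\triangle(B_N+\hh)$. The first two contribute $\les\#X$. The contribution of the third tends to zero as $N\to\infty$, because $|V|*\Gamma$ is summable. Letting $N\to\infty$ in \eqref{d1} and \eqref{d2}, we obtain \eqref{density}.

\emph{Step 4: conclusion.} Let $\bar\pi_s$ be the average of $\pi$ over a period cell. Only the cells which meet both $\Lambda$ and $\Lambda^c$ contribute to $\sum_{x\in\Lambda}(\pi(x)-\bar\pi_s)$, so this sum is $O(\eps\,\#\partial\Lambda)$. Moreover, $-\frac{d}{ds}\log Z^g_{n,s}(\Lambda,0)=\sum_{x\in\Lambda}\pi_\Lambda(x)$, and $Z^g_{n,s}(\Lambda,0)\to1$ as $s\to\infty$. Set $P_{n,s}:=\int_s^\infty\bar\pi_{s'}ds'$. Integrating \eqref{density} in $s$ and using \eqref{step2}, we get
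\[
\big|\log Z^g_{n,s}(\Lambda,\eta)-P_{n,s}\#\Lambda\big|\le C\beta e^{-\tau/3}\,\#\partial\Lambda\le\#\partial\Lambda
\]
for $\beta$ large. In particular, $P_{n,s}$ is the limit of $\log Z^g_{n,s}(\Lambda,0)/\#\Lambda$ along large cubes. The isometries of $\Z^d$ preserve the weights and act transitively on $\G$, so that $P_{n,s}$ does not depend on $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
The hypothesis $(S_0)$ is empty. Assume $(S_n)$, let $\gamma$ be of type $g$ with $\#[\gamma]=n+1$, and let $\eta$ be admissible for $(g,[\gamma])$. Write a droplet with contour $\gamma$ as $\xi=\gamma-g+\sum_{j=1}^k\xi_j$, as in (C2). By \eqref{relH},
\[
H(g+\xi|g)+\la V\eta,\xi\ra=H(\gamma|g)+\la V\eta,\gamma-g\ra+\sum_{j=1}^k\Big(H(g_j+\xi_j|g_j)+\la V\eta_j,\xi_j\ra\Big),
\]
where $\eta_j:=\gamma+\eta+\sum_{i<j}\xi_i-g_j$. The function $\eta_j$ vanishes on $\Lambda_j$. Moreover, $g_j+\eta_j$ takes the values $\pm1$ on $[\gamma]$ and equals $g+\eta$ elsewhere. Hence $\eta_j$ is admissible for $(g_j,\Lambda_j)$.

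Since $\#\Lambda_j\le n$, we can sum over $\xi_k$, then over $\xi_{k-1}$, and so on, using Proposition \ref{prop:surface} each time. With Lemma \ref{lem:r}, this gives
\[
\log W_s(\gamma,\eta)\le-(2\tau+s)|\gamma|+P_{n,s}\sum_j\#\Lambda_j+\sum_j\#\partial\Lambda_j .
\]
By the same proposition,
\[
\log Z^g_{\infty,s}([\gamma],\eta)\ge\log Z^g_{n,s}([\gamma],\eta)\ge P_{n,s}\#[\gamma]-\#\partial[\gamma].
\]
Since $P_{n,s}\ge0$, \eqref{count} shows that the ratio of $W_s(\gamma,\eta)$ to $Z^g_{\infty,s}([\gamma],\eta)$ is at most $e^{-(2\tau+s-C)|\gamma|}$. For $\tau\ge C$ this proves $(S_{n+1})$.
\end{proof}

\section{Gibbs states at low temperature}\label{sec:gibbs}

We now take $\beta$ large, $n=\infty$ and $s=0$, and we write $\mu^g_{\Lambda,\eta}$ for the law of $\sigma=g+\xi$. By Theorem \ref{thm:stable}, Lemma \ref{lem:swap} applies. By \eqref{compare}, the limit
\[
\mu^g:=\lim_{\Lambda\uparrow\Z^d}\mu^g_{\Lambda,0}
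\]
exists and does not depend on the sequence. An isometry of $\Z^d$ which maps $g$ to $g'$ therefore maps $\mu^g$ to $\mu^{g'}$. In particular, $\mu^g$ is invariant under the periods of $g$.

A finite perturbation $\sigma$ of $g$ has all its hulls in $B_{N+r+2h}$ if and only if $D(\sigma)\subset B_{N+2h}$, that is if and only if $\sigma=g$ outside $B_N$. Hence $\mu^g_N:=\mu^g_{B_{N+r+2h},0}$ is the Gibbs measure in $B_N$ with boundary condition $g$, and $\mu^g$ is a Gibbs state. By \eqref{cov},
\begin{equation}\label{bounds}
\mu^g(\sigma_x\ne g_x)\le e^{-\tau/3},\qquad|\Cov_{\mu^g}(\sigma_x,\sigma_y)|\le\Gamma(x-y).
\end{equation}
It remains to show that these states are extremal and that there are no other periodic ones.

\begin{lemma}\label{lem:all}
Let $\nu$ be a Gibbs state or one of the measures $\mu^g_N$. For distinct contours $\gamma_1,\dots,\gamma_k$,
\[
\nu(\gamma_1,\dots,\gamma_k\text{ are contours of }\sigma)\le\prod_je^{-\tau|\gamma_j|}.
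\]
\end{lemma}
\begin{proof}
Let $\gamma_1$ have the smallest hull, and let $g_1$ be its type. Condition on the spins outside $[\gamma_1]$, and assume that the event can still occur. The conditional weights of $\xi:=(\sigma-g_1)\one_{[\gamma_1]}$ are given by \eqref{weight}, with $g_1$ in place of $g$ and $\eta:=(\sigma-g_1)\one_{[\gamma_1]^c}$.

By (C3), the event has weight at most $W_0(\gamma_1,\eta)$. Again by (C3), $\gamma_2,\dots,\gamma_k$ are contours of $\sigma$ whenever $\xi$ is a $g_1$-family in $[\gamma_1]$. These configurations are also allowed under $\mu^g_N$, since their hulls stay in $B_{N+r+2h}$. Their total weight is $Z^{g_1}_{\infty,0}([\gamma_1],\eta)$. By \eqref{stable}, the probability in the statement is thus at most $e^{-\tau|\gamma_1|}$ times the one for $\gamma_2,\dots,\gamma_k$.
\end{proof}

Let $\Omega^g$ be the set of configurations $g+\xi$, where $\xi$ is a possibly infinite $g$-family. The droplets of $\xi$ correspond to the contours of $g+\xi$ with maximal hull. Hence the configuration determines $g$ and $\xi$, and the sets $\Omega^g$ are disjoint.

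\begin{lemma}\label{lem:finite}
Every periodic Gibbs state $\nu$ is carried by $\bigcup_g\Omega^g$.
\end{lemma}
\begin{proof}
We first exclude infinite clusters. Fix $k\ge1$, and let $D_k$ be the set of defects whose cluster contains at least $k$ defects. There is $\ell=\ell(k)$ such that $X_N:=\#(D_k\cap B_{N-\ell})$ depends only on the spins in $B_N$. Since $V$ is summable, changing the boundary condition changes the Gibbs probabilities in $B_N$ by a factor at most $e^{o(N^d)}$. By Jensen's inequality, for any $g\in\G$,
\[
\nu(X_N)\le\log\nu(e^{X_N})\le\log\mu^g_N\big(e^{\#D_k}\big)+o(N^d).
\]
Under $\mu^g_N$ we have $e^{\#D_k}\le\prod_\gamma\big(1+e^{|\gamma|}\one_{\{\gamma\text{ is a contour of }\sigma\}}\big)$, where the product runs over the contours with $|\gamma|\ge k$ and $[\gamma]\subset B_{N+r+2h}$. Expanding it, and using Lemma \ref{lem:all} and \eqref{count}, we get
\[
\log\mu^g_N\big(e^{\#D_k}\big)\le\sum_\gamma e^{(1-\tau)|\gamma|}\le e^{-k}\,\#B_{N+r+2h}.
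\]
Letting $N\to\infty$, we see that the average of $\nu(x\in D_k)$ over a period of $\nu$ is at most $e^{-k}$. Letting $k\to\infty$, we conclude that almost surely all clusters are finite.

By Lemma \ref{lem:all}, \eqref{count} and the Borel--Cantelli lemma, almost surely every site lies in finitely many hulls. The maximal hulls are then pairwise non-adjacent and contain all the defects. Replace $\sigma$ on each of them by the type of its contour. By Lemma \ref{lem:cut}, the resulting configuration has no defect, so it is some $g\in\G$. All these types are thus equal to $g$, and $\sigma\in\Omega^g$ by (C3).
\end{proof}

\begin{lemma}\label{lem:unique}
If a Gibbs state $\nu$ is carried by $\bigcup_g\Omega^g$, then $\nu=\sum_g\nu(\Omega^g)\mu^g$.
\end{lemma}
\begin{proof}
Condition on $g$ and on the droplets whose hull is not contained in $B_N$. Let $\eta_N$ be their sum, and let $\Lambda_N$ be the set of sites of $B_N$ not adjacent to their hulls. The conditioning fixes the spins outside $B_N$, and it leaves exactly the configurations $g+\eta_N+\xi$ with $\xi$ a $g$-family in $\Lambda_N$. Since $\nu$ is a Gibbs state, the conditional law of $g+\xi$ is $\mu^g_{\Lambda_N,\eta_N}$.

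Almost surely $\Lambda_N\uparrow\Z^d$. Hence $V\eta_N$, which is uniformly bounded, tends to zero pointwise. For a function $O$ of finitely many spins, \eqref{compare} then gives $\mu^g_{\Lambda_N,\eta_N}(O)-\mu^g_{\Lambda_N,0}(O)\to0$. The conditional expectation of $O$ thus converges almost surely to $\mu^g(O)$, and we conclude by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:general} and \ref{thm:main}]
The convergence in i) was shown above, and the estimates follow from \eqref{bounds} and Lemma \ref{lem:swap} with $c=c_P/12$. By Lemmas \ref{lem:finite} and \ref{lem:unique}, every periodic Gibbs state is a convex combination of the $\mu^g$.

The events $\{\sigma=g\text{ on }B_{2h}\}$, $g\in\G$, are disjoint, and for $\beta$ large each has probability more than $1/2$ under the corresponding $\mu^g$. The matrix of their probabilities is strictly diagonally dominant. Hence the $\mu^g$ are linearly independent, and the combination is unique.

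Applying this to $\nu=\mu^g$ gives $\mu^g(\Omega^g)=1$. If $\mu^g$ is a non-trivial convex combination of two Gibbs states, periodic or not, then both are carried by $\Omega^g$. By Lemma \ref{lem:unique} both equal $\mu^g$, which is therefore extremal. This proves Theorem \ref{thm:general}.

For \eqref{ham} we have $|V(z)|\les|z|^{-p}$ and $|\nabla V(z)|\les(1+|z|)^{-p-1}$. In the range of Theorem \ref{thm:main}, $p>\max(d+1/2,2d-2)$. Thus \eqref{hypV} holds, and \eqref{peierls} holds by Theorem \ref{thm:peierls}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torus}]
Any limit point of the measures on the tori is a Gibbs state invariant under all the isometries of $\Z^d$. These permute the $\mu^g$ transitively, so by Theorem \ref{thm:main} the limit point is the uniform mixture. Finally, $|\mu^g(\sigma_0\sigma_x)-g_0g_x|\le4e^{-c\beta}$, and the average of $g_0g_x$ over $\G_h$ is $\frac1d\sum_i\mathrm{tri}(x_i/h)$.
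\end{proof}

\end{document}
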